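\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ph}{P_{\mathrm h}}
\newcommand{\Pp}{P_{\mathrm p}}
\newcommand{\Sh}{S_{\mathrm h}}
\newcommand{\Spol}{S_{\mathrm p}}

\title{Delayed blow-up for the three-dimensional Euler equations\\ with fast transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Stratonovich transport noise acting on the velocity can delay blow-up in the
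three-dimensional incompressible Euler equations on the torus for an arbitrarily long time.
The noise conserves the energy and consists of one Brownian motion and one fixed analytic vector field.
At intensity $\varepsilon^{-1/2}$, all solutions starting in a given ball of $H^3$ exist up to a given time,
outside an event of probability $O(e^{-c/\varepsilon})$.
The proof relies on multirevolution averaging, with a family of two-dimensional Euler flows as limit model.
If the intensity is raised whenever the norm of the solution crosses prescribed levels,
every solution is almost surely global.
\end{abstract}

\section{Introduction}

The subject of this article is the lifespan of smooth solutions to the incompressible Euler equations
on $\T^3=(\R/2\pi\Z)^3$ with a Stratonovich transport noise,
\begin{equation}
\label{eq:euler}
du+(u\cdot\nabla)u\,dt+\nabla dp=\frac{1}{\sqrt{\varepsilon}}(\sigma\cdot\nabla)u\circ dW,
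\qquad \operatorname{div}u=0,\qquad u(0)=u_0.
\end{equation}
Here the velocity $u$ has zero mean, $p$ is the pressure, $W$ is a real Brownian motion, $\sigma$ is a smooth
divergence-free vector field independent of time, and $\varepsilon>0$ is small.
Noises of this form model advection by fast unresolved scales (see \cite{MR04} and the discussion in
\cite{Agresti24}), and they leave the kinetic energy unchanged along every path.
Without noise, smooth data can blow up in finite time, according to the recent preprints \cite{OpenAI26}
on $\R^3$ and \cite{ABC26} on $\T^3$.
The question whether transport noise can prevent, or at least delay, the singularities of an ideal fluid
is motivated by the regularization of linear transport equations in \cite{FGP10}.
To our knowledge it has remained open for \eqref{eq:euler}, even if arbitrarily many vector fields and
Brownian motions are allowed.

We show that a single vector field delays all singularities for as long as desired.
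Let $\sigma(x)=(f(x_3),1)$, where $f:\T\to\R^2$ is a trigonometric polynomial with zero mean and degree at
most $24$, and let $\tau_\varepsilon(u_0)$ be the lifespan of the solution in $H^3$.
For Lebesgue almost every such $f$ and all $R,T>0$, we prove that
\begin{equation}
\label{eq:informal}
\tau_\varepsilon(u_0)>T\ \text{ for all } \|u_0\|_{H^3}\le R,
\quad\text{with probability at least } 1-Ce^{-c/\varepsilon},
\end{equation}
where $C,c>0$ depend only on $f$, $R$ and $T$ (Theorem~\ref{thm:main}).
Smooth data remain smooth up to time $\tau_\varepsilon(u_0)$.
With the same field $\sigma$, a suitable time-dependent intensity gives global solutions with probability
close to one, and an intensity adapted to the size of the solution gives global solutions with probability
one (Theorem~\ref{thm:global}).

For viscous fluids, much more is known. Building on the scaling limit of Galeati \cite{Galeati20},
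Flandoli and Luo \cite{FL21} obtained global solutions with high probability for the Navier--Stokes equations
with a noise transporting the vorticity; see \cite{FGL21} for other dissipative equations.
The energy-conserving noise of \eqref{eq:euler}, with many vector fields, was treated by Agresti,
first with hyperviscosity \cite{Agresti24} and then for the Navier--Stokes equations themselves
\cite{Agresti26}. Lie transport noise is studied in \cite{ABL26} under a logarithmic hyperdissipation.
In all these works the noise enhances a dissipation that is already present, and this dissipation supplies
the estimates that are uniform in the noise.

For the Euler equations, the known positive results concern noises that are not of transport type.
Global solutions are obtained in \cite{GHV14} with high probability for a linear It\^o noise, and in
\cite{Bagnara23} almost surely for a nonlinear Stratonovich noise.
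The result closest to \eqref{eq:informal} is due to Jiao and Romito \cite{JR26}.
They delay blow-up with a pseudo-transport noise, a nonlocal variant of transport noise whose scaling limit
is a fractional dissipation. Its Fourier modes are chosen according to $R$, $T$ and the desired probability.
For transport noise itself, Hofmanov\'a, Lange and Pappalettera \cite{HLP22} showed that H\"older continuous
weak solutions remain non-unique.

Our argument uses no dissipation. Its starting point is the multirevolution idea of Laurent and Vilmart
\cite{LV20}: a fast Stratonovich noise with a periodic flow disappears at random revolution times,
and the motion observed at these times is governed by the zeroth Fourier mode of the filtered nonlinearity.
We take a field $\sigma$ whose flow is periodic. After one revolution every fluid particle is back in place,
but the pressure has shifted the phases of half of the velocity modes. We prove that these shifts destroy all
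resonances in which those modes take part, and what remains is two-dimensional.
Deducing long time existence from a globally regular resonant system is the strategy of Babin, Mahalov and
Nicolaenko \cite{BMN97} for rotating fluids (see also \cite{Schochet94}), and limit models made of
two-dimensional layers are known for strongly stratified fluids \cite{EM98}.
The Coriolis and buoyancy operators have constant coefficients and explicit eigenvalues, whereas ours has
neither. The two new steps are therefore the construction of Sobolev norms that are exactly preserved by the
noise, and the proof of nonresonance.

Section~\ref{sec:noise} presents the noise and the limit model.
Section~\ref{sec:analysis} contains the invariant norms, the study of resonances and the global regularity of
the limit model. The main theorems are stated and proved in Section~\ref{sec:long}.

\section{A multirevolution transport noise}
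\label{sec:noise}

We write $x=(y,z)\in\T^2\times\T$ and give the torus its normalized measure.
The $L^2$ product and norm are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, the supremum norm is
$\|\cdot\|_\infty$, and $\|\cdot\|_m$ is the Sobolev norm of integer order $m$.
From now on, $H^m$ denotes the Sobolev space of real divergence-free fields with zero mean,
and $P$ the orthogonal projection onto $H^0$. Equation \eqref{eq:euler} then reads
\begin{equation}
\label{eq:abstract}
du=\frac{1}{\sqrt{\varepsilon}}Au\circ dW+F(u)\,dt,\qquad
Au=P(\sigma\cdot\nabla u),\qquad F(u)=-P(u\cdot\nabla u).
\end{equation}
This is the form studied in \cite{LV20}, where $A$ is a matrix generating a periodic group and $F$ is
globally Lipschitz.

Let $E_L$ be the real vector space, of dimension $4L$, of trigonometric polynomials
$f(z)=\sum_{0<|j|\le L}\widehat f_je^{ijz}$ with values in $\R^2$.
For $f\in E_L$ with primitive $G$, we consider the divergence-free field and its flow
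\begin{equation}
\label{eq:sigma}
\sigma(y,z)=(f(z),1),\qquad \Phi_\theta(y,z)=\big(y+G(z+\theta)-G(z),\,z+\theta\big).
\end{equation}
Since $G$ is periodic, $\Phi_{2\pi}$ is the identity. With $w=\varepsilon^{-1/2}W$, the random flow
$\Phi_{w(t)}$ thus returns to the identity at the revolution times
\[
T_0=0,\qquad T_{N+1}=\inf\{t>T_N:\ |w(t)-w(T_N)|=2\pi\}.
\]

We shall see that $A$ generates a group $e^{\theta A}$ on each $H^m$.
As in \cite{LV20}, we remove the fast oscillation by setting $v(t)=e^{-w(t)A}u(t)$, which gives
\begin{equation}
\label{eq:filtered}
v'(t)=g_{w(t)}(v(t)),\qquad v(0)=u_0,\qquad g_\theta(v)=e^{-\theta A}F(e^{\theta A}v).
\end{equation}
For any continuous path $w$ with $w(0)=0$, we call $u\in C([0,\tau);H^3)$ a \emph{solution driven by $w$}
if \eqref{eq:filtered} holds in $H^2$.
For $w=\varepsilon^{-1/2}W$ and adapted $u$, this is equivalent to the It\^o form
$du=\varepsilon^{-1/2}Au\,dW+(2\varepsilon)^{-1}A^2u\,dt+F(u)\,dt$ of \eqref{eq:abstract} in $H^1$.
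To see this, apply the It\^o formula to each coefficient of $u$ in the eigenbasis of Lemma~\ref{lem:basis}.

A field $u\in H^0$ is called \emph{horizontal} if $u_3=0$, and \emph{poloidal} if it is orthogonal to all
horizontal fields. The corresponding orthogonal projections are $\Ph$ and $\Pp$.
On horizontal fields the pressure plays no role in $A$, so that $e^{\theta A}u=u\circ\Phi_\theta$ is periodic
in $\theta$. On poloidal fields, $e^{2\pi A}$ is in general not the identity.
The limit model is the two-dimensional Euler system in each plane $z=\text{const}$,
\begin{equation}
\label{eq:limit}
\partial_tU+U\cdot\nabla_yU+\nabla_y\bar p=0,\qquad \operatorname{div}_yU=0,\qquad U(0)=\Ph u_0,
\end{equation}
where horizontal fields are identified with $\R^2$-valued functions.
We show that, as $\varepsilon\to0$, the solution of \eqref{eq:euler} stays close to
\begin{equation}
\label{eq:approx}
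\bar u(t)=e^{w(t)A}\big(U(t)+\Pp u_0\big)=U(t)\circ\Phi_{w(t)}+e^{w(t)A}\Pp u_0 .
\end{equation}
In particular, $\Ph u(T_N)$ is close to $U(T_N)$, while the poloidal part only oscillates.

\section{Analysis of the exact solution and of the limit model}
\label{sec:analysis}

We first derive estimates that hold for every path $w$. We then study the eigenvalues of $A$, and finally the
system \eqref{eq:limit}. Constants may depend on $f$, but never on $w$ or $\varepsilon$.

\subsection{Sobolev norms preserved by the noise}

For $\xi\in\Z^2\setminus\{0\}$, we put $r=|\xi|$ and $\rho_s=r^2+s^2$, and we define the Hermitian matrix
\begin{equation}
\label{eq:J}
J_\xi(f)_{nl}=n\,\delta_{nl}+V_{nl},\qquad V_{nl}=c_{nl}\;\xi\cdot\widehat f_{n-l},\qquad
c_{nl}=\frac{r^2+nl}{\sqrt{\rho_n\rho_l}},\qquad n,l\in\Z .
\end{equation}
As $V$ is a bounded band matrix, $J_\xi(f)$ is self-adjoint on $\ell^2(\Z)$ with compact resolvent.

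\begin{lemma}
\label{lem:basis}
Let $D=(\partial_1,\partial_2,A)$. The complexification of $H^0$ has an orthonormal basis $(\varphi_j)$ of
smooth fields, each horizontal or poloidal, such that $D\varphi_j=is_j\varphi_j$ with
$s_j=(\xi_j,\lambda_j)\in\Z^2\times\R$ and $|s_j|\to\infty$.
The values of $s_j$ on the horizontal and on the poloidal elements form, respectively, the sets
\[
\Sh=\Z^3\setminus\{0\},\qquad
\Spol=\{(\xi,\lambda):\ \xi\in\Z^2\setminus\{0\},\ \lambda\in\operatorname{spec}J_\xi(f)\}.
\]
\end{lemma}

\begin{proof}
For $k=(\xi,n)\in\Z^3$ with $\xi\ne0$, the vectors $(\xi^\perp/r,0)$ and $p_k=|k|^{-1}(-n\xi/r,\,r)$ form an
orthonormal basis of $k^\perp$. For $\xi=0$, the plane $k^\perp$ is horizontal.
Hence the fields $p_ke^{ik\cdot x}$ are an orthonormal basis of the poloidal fields, and an orthonormal basis of
the horizontal fields is given by
\begin{equation}
\label{eq:horizontal}
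(\xi^\perp/r,0)\,e^{i\xi\cdot(y-G(z))+inz}\quad(\xi\ne0),\qquad
(1,0,0)e^{inz},\ (0,1,0)e^{inz}\quad(n\ne0).
\end{equation}
The operator $\sigma\cdot\nabla=\partial_z+f(z)\cdot\nabla_y$ multiplies each field in \eqref{eq:horizontal}
by $in$, and so does $A$.

Next, $\sigma\cdot\nabla(p_ke^{ik\cdot x})=i(n+\xi\cdot f(z))p_ke^{ik\cdot x}$ is orthogonal to all the fields
\eqref{eq:horizontal}, and $p_{(\xi,n)}\cdot p_{(\xi,l)}=c_{nl}$.
So $A$ acts as $iJ_\xi(f)$ on the poloidal fields of horizontal wave number $\xi$.
We choose an orthonormal eigenbasis of each $J_\xi(f)$.
Iterating the eigenvalue equation $(\lambda-n)a_n=(Va)_n$ shows that eigenvectors decay faster than any power
of $|n|$, so the corresponding fields are smooth.
\end{proof}

For $u=\sum_j\widehat u_j\varphi_j$, we define
\[
e^{\theta A}u=\sum_je^{i\theta\lambda_j}\widehat u_j\varphi_j,\qquad
\Pi_Ku=\sum_{|s_j|\le K}\widehat u_j\varphi_j .
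\]
These operators preserve real fields, since conjugation exchanges the eigenspaces of $s$ and $-s$.
They commute with each other and with $\Ph$ and $\Pp$.
One checks on \eqref{eq:horizontal} that $e^{\theta A}u=u\circ\Phi_\theta$ for horizontal $u$.
In the spirit of the commuting vector field method, we now use $A$ itself in place of the vertical derivative.

\begin{proposition}[Invariant norms]
\label{prop:norms}
For each integer $m\ge0$, the scalar product
\[
\langle u,\tilde u\rangle_m=\sum_{|\alpha|\le m}\langle D^\alpha u,D^\alpha\tilde u\rangle
\]
defines a norm $|\cdot|_m$ on $H^m$ equivalent to $\|\cdot\|_m$.
For this norm, $e^{\theta A}$ is a strongly continuous group of isometries, and $\Ph$, $\Pp$, $\Pi_K$ are
orthogonal projections. Moreover,
\begin{equation}
\label{eq:tail}
|u-\Pi_Ku|_m\le CK^{-1}|u|_{m+1},\qquad
\|\nabla u\|_\infty\le C_*\|u\|^{1/6}|u|_3^{5/6}\le C_*|u|_3 .
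\end{equation}
\end{proposition}

\begin{proof}
If $\operatorname{div}u=0$, then $\operatorname{div}(\sigma\cdot\nabla u)=f'(z)\cdot\nabla_yu_3$. Therefore
\[
A=\sigma\cdot\nabla+Z,\qquad Zu=-\nabla\Delta^{-1}\big(f'(z)\cdot\nabla_yu_3\big).
\]
We use this formula to extend $A$ to fields that need not be divergence-free.
The operator $Z$ is bounded in every Sobolev norm.
With $X=(\partial_1,\partial_2,\sigma\cdot\nabla)$ and $Z_\alpha=D^\alpha-X^\alpha$, it follows that $Z_0=0$ and
\begin{equation}
\label{eq:Z}
\|Z_\alpha u\|_l\le C\|u\|_{l+|\alpha|-1},\qquad l\ge0,\quad |\alpha|\ge1 .
\end{equation}
The bound $|u|_m\le C\|u\|_m$ is clear. Conversely, $\partial_z=\sigma\cdot\nabla-f\cdot\nabla_y$ gives, for
$m\geq1$,
\[
\|u\|_m\le C\sum_{|\alpha|\le m}\|X^\alpha u\|\le C|u|_m+C\|u\|_{m-1},
\]
and the equivalence follows by induction on $m$.

The components of $D$ are skew-symmetric on $H^1$ for the $L^2$ product, so the Parseval identity gives
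$|u|_m^2=\sum_j\big(\sum_{|\alpha|\le m}s_j^{2\alpha}\big)|\widehat u_j|^2$.
Conversely, if this sum is finite, then the smooth fields $\Pi_Ku$ form a Cauchy family in $H^m$, so $u\in H^m$.
The statements on the group and the projections follow, as does the first bound in \eqref{eq:tail}.
For the second, split the ordinary Fourier series at frequency $N$ to get
$\|\nabla u\|_\infty\le CN^{5/2}\|u\|+CN^{-1/2}\|u\|_3$, and optimize in $N$.
\end{proof}

The classical estimates on the Euler nonlinearity remain true in these norms.

\begin{lemma}
\label{lem:F}
For $m\ge3$, $F$ is a continuous quadratic map from $H^m$ to $H^{m-1}$. For $u,\tilde u\in H^3$,
\begin{align}
\label{eq:F1}
\|F(u)-F(\tilde u)\|&\le C(|u|_3+|\tilde u|_3)\,|u-\tilde u|_1,\\
\label{eq:F2}
|\langle F(u)-F(\tilde u),u-\tilde u\rangle|&\le\|\nabla\tilde u\|_\infty\|u-\tilde u\|^2,
\end{align}
and if $u$ is smooth,
\begin{equation}
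\label{eq:F3}
|\langle F(u),u\rangle_m|\le C_m\|\nabla u\|_\infty|u|_m^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because the Sobolev space of order $m-1\ge2$ is an algebra.
The bounds \eqref{eq:F1} and \eqref{eq:F2} follow from
$u\cdot\nabla u-\tilde u\cdot\nabla\tilde u=u\cdot\nabla(u-\tilde u)+(u-\tilde u)\cdot\nabla\tilde u$ and
$\operatorname{div}u=0$.

For \eqref{eq:F3}, we use $\|u\|_\infty\le C\|\nabla u\|_\infty$ and the product and commutator estimates of
\cite[Lemma 3.4]{MB02}, which give for $|\gamma|\le m$
\begin{equation}
\label{eq:moser}
\|u\cdot\nabla u\|_{m-1}+\|\nabla u\otimes\nabla u\|_{m-1}+\|[\partial^\gamma,u\cdot\nabla]u\|
\le C\|\nabla u\|_\infty\|u\|_m .
\end{equation}
Write $F(u)=-u\cdot\nabla u-\nabla p$, where $-\Delta p=\sum_{a,b}\partial_au_b\,\partial_bu_a$.
For $|\alpha|\le m$,
\begin{equation}
\label{eq:commute}
-D^\alpha F(u)-u\cdot\nabla D^\alpha u
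=[X^\alpha,u\cdot\nabla]u+Z_\alpha(u\cdot\nabla u)-u\cdot\nabla Z_\alpha u+D^\alpha\nabla p .
\end{equation}
We have $X^\alpha=\sum_{|\gamma|\le m}a_\gamma\partial^\gamma$ with smooth coefficients, so
\[
[X^\alpha,u\cdot\nabla]u=\sum_{|\gamma|\le m}
\Big(a_\gamma[\partial^\gamma,u\cdot\nabla]u-(u\cdot\nabla a_\gamma)\partial^\gamma u\Big).
\]
Also, $\|\nabla p\|_m\le C\|\nabla u\otimes\nabla u\|_{m-1}$.
By \eqref{eq:Z} and \eqref{eq:moser}, each of the four terms on the right of \eqref{eq:commute} has $L^2$ norm at
most $C\|\nabla u\|_\infty\|u\|_m$.
We conclude by pairing with $D^\alpha u$, since $\langle u\cdot\nabla D^\alpha u,D^\alpha u\rangle=0$.
\end{proof}

\begin{lemma}[Local solutions]
\label{lem:local}
For every continuous $w$ with $w(0)=0$ and every $u_0\in H^3$, there is a unique maximal solution
$u\in C([0,\tau);H^3)$ driven by $w$. It conserves the $L^2$ norm, and $|u(t)|_3\to\infty$ as $t\to\tau$ if
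$\tau<\infty$. If $u_0\in H^m$ with $m\ge3$, then $u\in C([0,\tau);H^m)$ and
\begin{equation}
\label{eq:growth}
|u(t)|_m\le|u_0|_m\exp\Big(C_m\int_0^t\|\nabla u(s)\|_\infty\,ds\Big),\qquad t<\tau .
\end{equation}
If $w$ is an adapted process, so is $u$.
The same deterministic statements hold for the equation $U'=\Ph F(U)$ on horizontal fields.
\end{lemma}

Given Lemma~\ref{lem:F}, this follows by the usual energy method. The details are in the appendix.

\subsection{Properties of the frequencies}

Our only hypothesis on $f$ is that no poloidal mode belongs to a resonant triad.

\begin{ass}
\label{ass:NR}
For all $s\in\Spol$ and $s',s''\in\Sh\cup\Spol$, we have $s+s'+s''\ne0$.
\end{ass}

The assumption fails for $f=0$, where the noise is a rigid translation. It is nevertheless generic, and in
particular it holds for some arbitrarily small $f$.

\begin{proposition}[Nonresonance]
\label{prop:NR}
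If $L\ge24$, then Assumption~\ref{ass:NR} holds for Lebesgue almost every $f\in E_L$.
\end{proposition}

We study the eigenvalues along the line $a\mapsto af$.
If $J$ is self-adjoint with compact resolvent and $V$ is bounded and self-adjoint, then all the eigenvalues of
$J+aV$ can be enumerated, with multiplicity, by real analytic functions of $a\in\R$
\cite[Chap.~VII, Theorem~3.9]{Kato}.
The eigenvalues of $J_\xi(0)$ are the integers, and they are simple.
For $k=(\xi,n)$, let $\lambda_k(a,f)$ be the eigenvalue of $J_\xi(af)$ on the branch through $n$ at $a=0$.
As $V_{nn}=0$, the Rayleigh--Schr\"odinger expansion reads
$\lambda_k(a,f)=n+a^2\lambda_k^{(2)}(f)+a^3\lambda_k^{(3)}(f)+O(a^4)$, with
\begin{equation}
\label{eq:RS}
\lambda_k^{(2)}(f)=\sum_{l\ne n}\frac{|V_{nl}|^2}{n-l},\qquad
\lambda_k^{(3)}(f)=\sum_{l,l'\ne n}\frac{V_{nl}V_{ll'}V_{l'n}}{(n-l)(n-l')} .
\end{equation}
The sums are finite, so these coefficients are polynomials on $E_L$.

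\begin{lemma}
\label{lem:coefficients}
Let $b\in\R^2$ and $1\le j\le L/2$. Then
\[
\lambda_k^{(2)}(2b\cos jz)=(\xi\cdot b)^2\alpha_k(j),\qquad
\lambda_k^{(3)}(2b\cos jz+2b\cos 2jz)=(\xi\cdot b)^3\beta_k(j),
\]
where $\alpha_k$ and $\beta_k$ are the rational functions
\[
\alpha_k(t)=\frac{-4nr^2t^2}{\rho_n\rho_{n-t}\rho_{n+t}},\qquad
\beta_k(t)=\frac{r^2}{\rho_n}\bigg(\frac{2(3\rho_n+t^2)}{\rho_{n-t}\rho_{n+t}}
-\sum_\pm\frac{3\rho_{n\pm t}+t^2}{\rho_{n\pm t}\rho_{n\pm2t}}\bigg).
\]
The function $\beta_k$ depends only on $r$ and $|n|$. If $n\ne0$, it has a pole at $t=(-n+ir)/2$.
If $n=0$, then
\begin{equation}
\label{eq:beta0}
\beta_k(t)=\frac{12r^2t^2}{(r^2+t^2)^2(r^2+4t^2)} .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq:J} we get $1-c_{nl}^2=r^2(n-l)^2/(\rho_n\rho_l)$.
For $f=2b\cos jz$, the first sum in \eqref{eq:RS} equals
$(\xi\cdot b)^2(c_{n,n-j}^2-c_{n,n+j}^2)/j=(\xi\cdot b)^2\alpha_k(j)$.

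For $f=2b\cos jz+2b\cos2jz$, a term of the second sum vanishes unless $\{n,l,l'\}$ is an arithmetic progression
of step $j$. With $\chi_l=c_{l-j,l}\,c_{l,l+j}\,c_{l-j,l+j}$, the three progressions containing $n$ give
\[
\lambda_k^{(3)}(f)=(\xi\cdot b)^3\,\frac{\chi_{n+j}-2\chi_n+\chi_{n-j}}{j^2}.
\]
The three factors $c_1,c_2,c_3$ of $\chi_l$ are the scalar products of three coplanar unit vectors, so the Gram
determinant $1+2c_1c_2c_3-c_1^2-c_2^2-c_3^2$ vanishes. Hence
\[
1-\chi_l=\frac12\sum_{\nu=1}^3(1-c_\nu^2)
=\frac{r^2j^2}{2}\,\frac{\rho_{l+j}+\rho_{l-j}+4\rho_l}{\rho_{l-j}\rho_l\rho_{l+j}}
=\frac{r^2j^2(3\rho_l+j^2)}{\rho_{l-j}\rho_l\rho_{l+j}} .
\]
This gives the formula for $\beta_k$, which is even in $n$ and reduces to \eqref{eq:beta0} for $n=0$.
If $n\ne0$ and $t=(-n+ir)/2$, the only vanishing factor in the denominators is $\rho_{n+2t}$.
The corresponding numerator is $3\rho_{n+t}+t^2=n^2+2r^2+inr\ne0$.
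\end{proof}

\begin{lemma}
\label{lem:polynomials}
Let $L\ge24$ and $q\in\{1,2,3\}$. Let $k_l=(\xi_l,n_l)\in\Z^3\setminus\{0\}$, $l=1,2,3$, satisfy
$k_1+k_2+k_3=0$, with $\xi_l\ne0$ for $l\le q$. Then the polynomials $\sum_{l\le q}\lambda_{k_l}^{(2)}$ and
$\sum_{l\le q}\lambda_{k_l}^{(3)}$ do not both vanish identically on $E_L$.
\end{lemma}

\begin{proof}
Suppose that they do. By Lemma~\ref{lem:coefficients}, for all $b\in\R^2$ and $t=1,\dots,12$,
\begin{equation}
\label{eq:identities}
\sum_{l\le q}(\xi_l\cdot b)^2\alpha_{k_l}(t)=0,\qquad \sum_{l\le q}(\xi_l\cdot b)^3\beta_{k_l}(t)=0 .
\end{equation}
Each $\alpha_k$ and $\beta_k$ is a rational function of $t^2$ that vanishes at infinity, with a denominator of
degree at most $4$ in $t^2$ that has no zero for real $t$.
Both sums in \eqref{eq:identities} thus have numerators of degree at most $11$ in $t^2$, and they vanish
identically in $t$. We write $r_l=|\xi_l|$, and note that no two of the $k_l$ are opposite, since the third one is
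not zero.

Assume first that $n_l\ne0$ for some $l\le q$, say $n_1\ne0$.
Adding the first identity for $b=(1,0)$ and $b=(0,1)$ gives $\sum_{l\le q}r_l^2\alpha_{k_l}=0$.
The function $r^2\alpha_k$ is $n$ times a function determined by $(|n|,r)$, and for $n\ne0$ its poles are exactly
$\pm n\pm ir$. Looking at the pole $n_1+ir_1$, we see that the $n_l$ with $l\le q$ and
$(|n_l|,r_l)=(|n_1|,r_1)$ sum to zero. So there are exactly two such indices, say $1$ and $2$, and
$n_2=-n_1$, $n_3=0$.
Then $\beta_{k_1}=\beta_{k_2}$ has a pole at $(-n_1+ir_1)/2$.
If $q=3$, the function $\beta_{k_3}$ is regular there, as its poles are purely imaginary by \eqref{eq:beta0}.
The second identity now gives $(\xi_1\cdot b)^3+(\xi_2\cdot b)^3=0$ for all $b$.
Hence $k_2=-k_1$, a contradiction.

Assume now that $n_l=0$ for all $l\le q$. By \eqref{eq:beta0}, $\beta_{k_l}$ has a double pole at $ir_1$ exactly
when $r_l=r_1$. Therefore
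\[
\sum_{l\le q,\ r_l=r_1}(\xi_l\cdot b)^3=0\qquad\text{for all } b\in\R^2 .
\]
With one term, this forces $\xi_1=0$. With two terms, it makes two of the $k_l$ opposite.
With three terms, the sum equals $3(\xi_1\cdot b)(\xi_2\cdot b)(\xi_3\cdot b)$ because $\xi_1+\xi_2+\xi_3=0$,
and this is a nonzero polynomial. All cases are excluded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:NR}]
There are countably many tuples $(q,k_1,k_2,k_3)$ as in Lemma~\ref{lem:polynomials}.
So almost every $f\in E_L$ has the property that, for each of them, one of the two polynomials is nonzero at $f$.
Fix such an $f$. If $af$ violates Assumption~\ref{ass:NR}, then $a$ is a zero of a real analytic function
\[
a\longmapsto\sum_{l\le q}\big(\xi_l,\lambda_{k_l}(a,f)\big)+\sum_{q<l\le3}k_l ,
\]
where $q\in\{1,2,3\}$, $k_l\in\Z^3\setminus\{0\}$, and $\xi_l\ne0$ for $l\le q$.
Its value at $a=0$ is $k_1+k_2+k_3$. If this value is zero, its second or third Taylor coefficient is not, by the
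choice of $f$. Hence $af$ satisfies the assumption for all but countably many $a$.

Let $\mathcal N\subset E_L$ be the set where the assumption fails.
For each $K$, the set of $f$ having a resonant triple with $|s|,|s'|,|s''|\le K$ is closed.
Indeed, the spectra of $J_\xi(f)$ and $J_\xi(\tilde f)$ are at Hausdorff distance at most
$\|J_\xi(f)-J_\xi(\tilde f)\|_{\ell^2\to\ell^2}$. Thus $\mathcal N$ is a Borel set, and the Tonelli theorem gives
\[
\operatorname{Leb}(\mathcal N)\int_1^2a^{-4L}\,da=\int_{E_L}\int_1^2\mathbf 1_{\mathcal N}(af)\,da\,df=0 .
\qedhere
\]
\end{proof}

\subsection{Global regularity of the limit model}

Let $U\in H^3$ be horizontal, and let $\bar p(\cdot,z)$ be the two-dimensional pressure of $U(\cdot,z)$.
The field $U\cdot\nabla_yU+\nabla_y\bar p$ is horizontal, and $(\nabla_y\bar p,0)$ is orthogonal to all horizontal
fields. Hence $\Ph F(U)=-U\cdot\nabla_yU-\nabla_y\bar p$, and \eqref{eq:limit} is the equation $U'=\Ph F(U)$.
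By \eqref{eq:sigma}, the layer $z$ of $U\circ\Phi_\theta$ is a translate of the layer $z+\theta$ of $U$.
The two-dimensional Euler nonlinearity commutes with translations, so
$\Ph F(U\circ\Phi_\theta)=(\Ph F(U))\circ\Phi_\theta$. In other words,
\begin{equation}
\label{eq:equivariance}
\Ph\,g_\theta(\Ph v)=\Ph F(\Ph v)=:\bar g(v)\qquad\text{for all }\theta\in\R,\ v\in H^3 .
\end{equation}

\begin{proposition}[Limit model]
\label{prop:limit}
For every $u_0\in H^3$, the solution $U$ of \eqref{eq:limit} is global.
The function $\bar v=U+\Pp u_0$ solves $\bar v'=\bar g(\bar v)$, $\bar v(0)=u_0$.
For all $R,T>0$ there is $M_0=M_0(R,T)$ such that $\sup_{t\le T}|\bar v(t)|_3\le M_0$ whenever $|u_0|_3\le R$.
\end{proposition}

\begin{proof}
Suppose first that $U(0)$ is smooth with $|U(0)|_3\le R$.
By Lemma~\ref{lem:local}, $U$ is smooth on its maximal interval $[0,\tau)$, and it suffices to bound
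$\|\nabla U\|_\infty$ on $[0,\tau)\cap[0,T]$ in terms of $R$ and $T$.

The layer mean $\mu(z)=\int_{\T^2}U\,dy$ does not depend on time, and $\zeta=\partial_1U_2-\partial_2U_1$
satisfies $\partial_t\zeta+U\cdot\nabla_y\zeta=0$.
Fix $z$, and let $\|\cdot\|_{L^p}$ denote the norm on the corresponding layer.
We have $H^3\subset C^1(\T^3)$, and traces of $W^{1,2}(\T^3)$ functions lie in $W^{1/2,2}(\T^2)\subset L^4(\T^2)$.
Thus, uniformly in $z$,
\[
|\mu'(z)|+\|\zeta(0)\|_{L^\infty}+\|\nabla_y\zeta(0)\|_{L^4}+\|\partial_z\zeta(0)\|_{L^4}\le CR .
\]
The norm $\|\zeta\|_{L^\infty}$ is conserved. Differentiating the equation for $\zeta$ in $y$, and using the
two-dimensional form of the logarithmic inequality of \cite{BKM84}, we have
\[
\frac{d}{dt}\|\nabla_y\zeta\|_{L^4}\le\|\nabla_yU\|_{L^\infty}\|\nabla_y\zeta\|_{L^4},\qquad
\|\nabla_yU\|_{L^\infty}\le C(1+\|\zeta\|_{L^\infty})\log(e+\|\nabla_y\zeta\|_{L^4}).
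\]
The Gronwall lemma, applied to $\log(e+\|\nabla_y\zeta\|_{L^4})$, bounds $\|\nabla_y\zeta\|_{L^4}$ and
$\|\nabla_yU\|_{L^\infty}$ by a constant $C(R,T)$.

For the vertical derivative, we have $(\partial_t+U\cdot\nabla_y)\partial_z\zeta=-\partial_zU\cdot\nabla_y\zeta$.
The Biot--Savart kernel belongs to $L^{4/3}(\T^2)$, so
$\|\partial_zU\|_{L^\infty}\le|\mu'(z)|+C\|\partial_z\zeta\|_{L^4}$. Hence
\[
\frac{d}{dt}\|\partial_z\zeta\|_{L^4}\le C(R,T)\big(1+\|\partial_z\zeta\|_{L^4}\big).
\]
This bounds $\|\partial_zU\|_{L^\infty}$ uniformly in $z$. By \eqref{eq:growth}, $\tau=\infty$ and
$\sup_{t\le T}|U(t)|_3\le C(R,T)$.

For general $u_0$, consider the solutions with smooth data $\Pi_K\Ph u_0$. They satisfy the bound just proved, and
by \eqref{eq:F2} they converge in $L^2$ to $U(t)$ for each $t<\tau$. So $U$ satisfies the same bound, and
$\tau=\infty$. Finally $\Ph\bar v=U$ and $|\Pp u_0|_3\le R$, which gives the claims on $\bar v$.
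\end{proof}

\section{Long time existence}
\label{sec:long}

We can now state the two main results. In both, $\sigma$ is given by \eqref{eq:sigma} and $f$ satisfies
Assumption~\ref{ass:NR}. By Proposition~\ref{prop:NR}, this covers almost every $f\in E_L$ when $L\ge24$.

\begin{theorem}
\label{thm:main}
For all $R,T>0$ there is $M=M(R,T)\ge R$ with the following property.
For every $\eta\in(0,1]$ there are constants $C,c>0$ and events $\Omega_\varepsilon$, $\varepsilon>0$, determined by
$W|_{[0,T]}$, such that
\begin{equation}
\label{eq:probability}
\Prob(\Omega_\varepsilon)\ge1-Ce^{-c/\varepsilon},
\end{equation}
and on $\Omega_\varepsilon$, for every $u_0\in H^3$ with $|u_0|_3\le R$, the solution of \eqref{eq:euler} satisfies
\begin{equation}
\label{eq:conclusion}
\tau>T,\qquad \sup_{t\le T}|u(t)|_3\le M,\qquad \sup_{t\le T}\|\nabla(u-\bar u)(t)\|_\infty\le\eta,
\end{equation}
where $\tau=\tau_\varepsilon(u_0)$ and $\bar u$ is given by \eqref{eq:approx}.
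Almost surely, $\Omega_\varepsilon$ occurs for all small enough $\varepsilon$. In particular, almost surely,
$\inf_{|u_0|_3\le R}\tau_\varepsilon(u_0)\to\infty$ as $\varepsilon\to0$ for every $R$.
\end{theorem}

In the second theorem, the factor $\varepsilon^{-1/2}$ in \eqref{eq:euler} is replaced by a piecewise constant
intensity $\kappa(t)$. The solution is then driven by $w(t)=\int_0^t\kappa\,dW$, and its energy is still conserved.

\begin{theorem}
\label{thm:global}
There are levels $0=R_0<R_1<\cdots$ tending to infinity and numbers $\kappa_j>0$, depending only on $f$, such that
the following holds.
\begin{enumerate}
\item Let $j\ge1$ and $\kappa(t)=\kappa_{j+\lfloor t\rfloor}$. With probability at least $1-2^{1-j}$, all solutions
with $|u_0|_3\le R_j$ are global.
\item Let $\kappa(t)=\kappa_j$ as long as $R_j\le\max_{s\le t}|u(s)|_3<R_{j+1}$. For every $u_0\in H^3$, the solution
is almost surely global.
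\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:local}, in both theorems the solutions keep any higher Sobolev regularity of their initial data.

\begin{remark}
We do not claim global existence for a fixed constant intensity, and the proof gives no explicit rate at which
$\tau_\varepsilon$ tends to infinity. It also does not cover the circulation-preserving Lie transport noise.
For that noise, the field \eqref{eq:sigma} generates an exactly periodic group, and the resonances persist.
\end{remark}

The proofs combine a deterministic averaging estimate with bounds on oscillatory integrals of the Brownian path.

\subsection{Averaging error}

The path enters only through the integrals
\[
I_\lambda^w(t)=\int_0^te^{i\lambda w(s)}\,ds,\qquad\lambda\ne0 .
\]
At revolution times and for integer $\lambda$, these are, up to normalization, the first order random coefficients
of \cite{LV20}. They are also the basic objects in the pathwise theory of modulated dispersion \cite{CG15}.

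\begin{proposition}[Pathwise averaging]
\label{prop:averaging}
Under Assumption~\ref{ass:NR}, for all $R,T>0$ there is $M\ge R$ with the following property.
For every $\eta\in(0,1]$ there are a finite set $\Lambda\subset\R\setminus\{0\}$ and $\delta>0$ such that, if
\begin{equation}
\label{eq:good}
\sup_{t\le T}|I_\lambda^w(t)|\le\delta\qquad\text{for all }\lambda\in\Lambda,
\end{equation}
then every solution driven by $w$ with $|u_0|_3\le R$ satisfies \eqref{eq:conclusion}.
\end{proposition}

\begin{proof}
With the constants of \eqref{eq:tail}, \eqref{eq:growth} and Proposition~\ref{prop:limit}, set
\[
M=R\exp\big(C_3T(C_*M_0+1)\big).
\]
Let $t_*$ be the supremum of the times $t\le T$, $t<\tau$, such that $|u|_3\le2M$ on $[0,t]$.
By Lemma~\ref{lem:local}, $t_*<\tau$. We work on $[0,t_*]$, and $C$ denotes constants depending only on $f$, $R$
and $T$.

Let $h=v-\bar v$, so that $h(0)=0$ and $u-\bar u=e^{wA}h$. Since $e^{\theta A}$ is an isometry,
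\begin{equation}
\label{eq:apriori}
|\bar v|_3+|h|_3+\|\bar v'\|+\|h'\|\le C .
\end{equation}
Define $\Gamma_\theta(a,b)=\langle g_\theta(a)-\bar g(a),b\rangle$.
Applying \eqref{eq:F2} to $u$ and $\bar u$, and using $\|\nabla\bar u\|_\infty\le C_*M_0$, we get
\begin{equation}
\label{eq:error}
\frac12\frac{d}{dt}\|h\|^2=\langle g_w(v)-g_w(\bar v),h\rangle+\Gamma_w(\bar v,h)
\le C_*M_0\|h\|^2+\Gamma_w(\bar v,h).
\end{equation}
By \eqref{eq:F1}, \eqref{eq:tail} and \eqref{eq:apriori}, for all $K\ge1$ and $\theta\in\R$,
\begin{equation}
\label{eq:truncation}
|\Gamma_\theta(\bar v,h)-\Gamma_\theta(\Pi_K\bar v,\Pi_Kh)|\le C/K .
\end{equation}

For real fields $a,b$ in the range of $\Pi_K$, we have the finite expansion
\[
\langle g_\theta(a),b\rangle=\sum_{j_1,j_2,j_3}\gamma_{j_1j_2j_3}\,
e^{i\theta(\lambda_{j_1}+\lambda_{j_2}+\lambda_{j_3})}\,\widehat a_{j_1}\widehat a_{j_2}\widehat b_{j_3},\qquad
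\gamma_{j_1j_2j_3}=-\int_{\T^3}(\varphi_{j_1}\cdot\nabla\varphi_{j_2})\cdot\varphi_{j_3}\,dx,
\]
where the dot products are bilinear. The coefficient $\gamma_{j_1j_2j_3}$ vanishes unless
$\xi_{j_1}+\xi_{j_2}+\xi_{j_3}=0$.
The terms with three horizontal modes add up to $\langle g_\theta(\Ph a),\Ph b\rangle$, which equals
$\langle\bar g(a),b\rangle$ by \eqref{eq:equivariance}.
So $\Gamma_\theta(a,b)$ is the sum of the terms that have $\xi_{j_1}+\xi_{j_2}+\xi_{j_3}=0$ and at least one poloidal
mode. By Assumption~\ref{ass:NR}, their frequencies $\lambda_{j_1}+\lambda_{j_2}+\lambda_{j_3}$ form a finite set
$\Lambda_K$ that does not contain $0$.

It follows that $\Gamma_{w(t)}(\Pi_K\bar v,\Pi_Kh)=\sum_{\lambda\in\Lambda_K}e^{i\lambda w(t)}\psi_\lambda(t)$.
By \eqref{eq:apriori}, the functions $\psi_\lambda$ and their derivatives are bounded in terms of $f$, $R$, $T$ and $K$.
If \eqref{eq:good} holds with $\Lambda=\Lambda_K$, an integration by parts gives
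\[
\bigg|\int_0^t\Gamma_w(\Pi_K\bar v,\Pi_Kh)\,ds\bigg|
\le\sum_{\lambda\in\Lambda_K}\bigg|I_\lambda^w(t)\psi_\lambda(t)-\int_0^tI_\lambda^w\psi_\lambda'\,ds\bigg|
\le C(K)\,\delta .
\]
Together with \eqref{eq:error}, \eqref{eq:truncation} and the Gronwall lemma, this yields
$\|h\|^2\le C(K^{-1}+C(K)\delta)$. By \eqref{eq:tail} and \eqref{eq:apriori},
\[
\|\nabla(u-\bar u)\|_\infty\le C_*\|h\|^{1/6}|h|_3^{5/6}\le C\big(K^{-1}+C(K)\delta\big)^{1/12}.
\]
We choose first $K$ and then $\delta$ so that the right-hand side is at most $\eta$.
Then $\|\nabla u\|_\infty\le C_*M_0+1$, and \eqref{eq:growth} gives $|u|_3\le M$ on $[0,t_*]$.
By continuity, $t_*=T$.
\end{proof}

\subsection{Oscillatory integrals and proof of the theorems}

\begin{lemma}
\label{lem:oscillatory}
Let $w=\varepsilon^{-1/2}W$, $\lambda\ne0$ and $\delta,T>0$. If $\varepsilon\le\delta\lambda^2/8$, then
\[
\Prob\Big(\sup_{t\le T}|I_\lambda^w(t)|>\delta\Big)\le4\exp\Big(-\frac{\delta^2\lambda^2}{64T\varepsilon}\Big).
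\]
Moreover, $\sup_{t\le T}|I_\lambda^w(t)|\to0$ almost surely as $\varepsilon\to0$.
\end{lemma}

\begin{proof}
Let $\omega=\lambda\varepsilon^{-1/2}$. As in the moment computations of \cite{LV20}, we use the It\^o formula to write
\[
I_\lambda^w(t)=\frac{2i}{\omega}\int_0^te^{i\omega W}\,dW-\frac{2}{\omega^2}\big(e^{i\omega W(t)}-1\big).
\]
The last term has modulus at most $4/\omega^2\le\delta/2$. So if $|I_\lambda^w(t)|>\delta$, the real or the imaginary part
of the stochastic integral exceeds $a=\delta|\omega|/(4\sqrt2)$ in absolute value.
Each is a continuous martingale whose quadratic variation on $[0,T]$ is at most $T$.
By the exponential martingale inequality \cite[Chap.~IV]{RY99}, each leaves $[-a,a]$ before time $T$ with probability
at most $2e^{-a^2/(2T)}$. This proves the estimate.

Almost surely, the occupation measure of $W$ on $[0,t]$ has an integrable density for every $t$
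\cite[Chap.~VI]{RY99}. By the Riemann--Lebesgue lemma, $I_\lambda^w(t)\to0$ for every $t$.
The convergence is uniform on $[0,T]$ because $I_\lambda^w$ is $1$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M$, $\Lambda$ and $\delta$ from Proposition~\ref{prop:averaging}, and let $\Omega_\varepsilon$ be the event that
$w=\varepsilon^{-1/2}W$ satisfies \eqref{eq:good}. On this event, \eqref{eq:conclusion} holds for all $|u_0|_3\le R$.
Since $\Lambda$ is finite, Lemma~\ref{lem:oscillatory} gives \eqref{eq:probability} for small $\varepsilon$, and hence for
all $\varepsilon$ after increasing $C$. The same lemma shows that, almost surely, $\Omega_\varepsilon$ occurs for all small
$\varepsilon$. The last claim follows by letting $R$ and $T$ run over the positive integers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Set $R_1=1$ and $R_{j+1}=M(R_j,1)+1$. For $j\ge1$, choose $\varepsilon_j$ so that the event of Theorem~\ref{thm:main} for
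$(R,T,\eta)=(R_j,1,1)$ has probability at least $1-2^{-j}$. Let $\kappa_j=\varepsilon_j^{-1/2}$ and $\kappa_0=\kappa_1$.
By the group property, if $u$ is driven by $w$, then $u(t_0+\cdot)$ is driven by $w(t_0+\cdot)-w(t_0)$.

For the first statement, consider for each $l\ge0$ the event of index $j+l$ for the Brownian motion $W(l+\cdot)-W(l)$.
All these events occur with probability at least $1-\sum_{l\ge0}2^{-j-l}=1-2^{1-j}$.
On their intersection, an induction gives $\tau>l$ and $|u(l)|_3\le R_{j+l}$ for every $l$.

For the second statement, let $t_j\in(0,\infty]$ be the first time at which $|u|_3=R_j$, for the indices $j$ such that
$R_j>|u_0|_3$. The intensity is constant between consecutive stopping times $t_j$, so Lemma~\ref{lem:local} defines a
unique solution on $[0,\sup_jt_j)$.
On $\{t_j<\infty\}$, the process $W(t_j+\cdot)-W(t_j)$ is a Brownian motion independent of the past, $|u(t_j)|_3=R_j$, and
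the intensity is $\kappa_j$ until $t_{j+1}$. As $M(R_j,1)<R_{j+1}$, we obtain
\[
\Prob(t_j<\infty,\ t_{j+1}\le t_j+1)\le2^{-j}.
\]
The Borel--Cantelli lemma gives $\sup_jt_j=\infty$ almost surely.
\end{proof}

\begin{remark}
The order $1/\varepsilon$ of the exponent in \eqref{eq:probability} is optimal as soon as the ball $|u_0|_3\le R$ contains a
datum whose deterministic solution $u^0$ blows up before $T$, such as that of \cite{ABC26}.
Indeed, choose $t_1<T$ before the blow-up time with $|u^0(t_1)|_3>M$. Suppose that $|w|\le\delta$ and $|u|_3\le M$ on $[0,t_1]$.
By \eqref{eq:F1}, $\|g_\theta(a)-F(a)\|\le C|\theta|\,|a|_3^2$, and then \eqref{eq:F2} gives $\|v(t_1)-u^0(t_1)\|\le C\delta$.
This is impossible for small $\delta$, because the ball $\{|a|_3\le M\}$ is closed in $L^2$.
So \eqref{eq:conclusion} fails on the event $\{\sup_{t\le t_1}|W(t)|\le\delta\sqrt\varepsilon\}$, whose probability is at least
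$C^{-1}e^{-C/\varepsilon}$.
\end{remark}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We follow the energy method of \cite[Chap.~3]{MB02}.
By \eqref{eq:F2} and the Gronwall lemma, \eqref{eq:filtered} has at most one solution that is continuous in $L^2$ and
bounded in $H^3$. Such a solution conserves the $L^2$ norm, since $\langle F(u),u\rangle=0$.

Let $u_0\in H^m$, and consider the finite-dimensional equation
\[
v_K'=\Pi_Kg_{w(t)}(v_K),\qquad v_K(0)=\Pi_Ku_0 .
\]
With $u_K=e^{wA}v_K$, Proposition~\ref{prop:norms} and \eqref{eq:F3} give
\[
\Big|\frac12\frac{d}{dt}|v_K|_m^2\Big|=|\langle F(u_K),u_K\rangle_m|
\le C_m\|\nabla u_K\|_\infty|v_K|_m^2\le C_mC_*|v_K|_3|v_K|_m^2 .
\]
For $m=3$, this yields $|v_K|_3\le2|u_0|_3$ on $[0,t_0]$ with $t_0=c/(1+|u_0|_3)$.
For general $m$, it then bounds $|v_K|_m$ on the same interval, uniformly in $K$.

As $g_w(v_K)$ is bounded in $H^2$, we have $\|v_K'-g_w(v_K)\|\le C/K$.
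By \eqref{eq:F2}, $(v_K)$ is a Cauchy family in $C([0,t_0];H^0)$. By interpolation it converges in $C([0,t_0];H^2)$, and by
\eqref{eq:tail} the gradients $\nabla u_K$ converge uniformly.
The limit $v$ solves \eqref{eq:filtered} in $L^2$ and is weakly continuous in $H^m$.
It satisfies \eqref{eq:growth} by weak lower semicontinuity of the norm.

In particular $\limsup_{t\to0}|v(t)|_m\le|u_0|_m$, so $v$ is right-continuous in $H^m$ at $t=0$.
The same construction can be started from any time, forwards or backwards. By uniqueness, $v\in C([0,t_0];H^m)$, and
\eqref{eq:filtered} holds in $H^2$.
Since $t_0$ depends only on the $H^3$ norm, iteration gives the maximal solution, the blow-up criterion, and
\eqref{eq:growth} on $[0,\tau)$. Each $v_K(t)$ is a continuous function of the initial datum and of $w|_{[0,t]}$, so the solution
is adapted whenever $w$ is.

Finally, $\Ph$ is an orthogonal projection for each $\langle\cdot,\cdot\rangle_m$ and commutes with $\Pi_K$.
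Hence $\Ph F$ satisfies Lemma~\ref{lem:F} on horizontal fields, and the same proof with $w=0$ applies to $U'=\Ph F(U)$.
\end{proof}

\end{document}
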